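\documentclass[10pt,oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{parn}{}[subsection]
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Fano varieties with $\eps$-lc singularities: optimal dependence on $\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the anticanonical volume of an $n$-dimensional $\eps$-lc Fano variety $X$ lies between $c\eps^{n}$ and $C\eps^{-(2^{n}-n-1)}$, that $|-mK_X|$ is birational for $m\geq C/\eps$, and that the $\alpha$-invariant of $X$ is at least $c\eps^{2^{n}-1}$, where $c$ and $C$ depend only on $n$. For an $\eps$-lc log Calabi-Yau fibration with rationally connected general fibers of dimension $r$, we prove that the base is $c\eps^{2^{r}}$-lc. Toric varieties and toric pairs show that these exponents are optimal.
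\end{abstract}
\maketitle

\section*{Introduction}

Fano varieties of a given dimension $n$ with klt singularities do not form a bounded family as soon as $n\geq2$. Birkar \cite{Bi19,Bi21} proved that boundedness holds once the log discrepancies are required to be at least some fixed $\eps>0$, as conjectured by Alexeev and the Borisov brothers. For such an $\eps$-lc Fano variety $X$, the volume $(-K_X)^n$, the least $m$ for which $|-mK_X|$ is birational, and the log canonical thresholds of anticanonical $\Q$-divisors are therefore controlled by $n$ and $\eps$. Birkar \cite{BiF} also proved the relative counterpart predicted by McKernan and Shokurov: the base of a Fano fibration with $\eps$-lc total space is $\delta$-lc, for some $\delta>0$ depending on $\eps$ and the dimension.

These theorems leave open the problem of how the bounds degenerate when $\eps$ tends to $0$. Toric varieties suggest precise answers. Ambro \cite{Am16} showed that, in the toric case, the smallest threshold has order $\eps^{2^n-1}$, and his examples have volume of order $\eps^{-(2^n-n-1)}$. For toric fibrations of relative dimension $r$, B.~Chen \cite{Ch2} showed that the optimal $\delta$ has order $\eps^{2^r}$. Without a torus action, the optimal order of the upper bound for the volume was obtained by Jiang \cite{Ji13} for surfaces and by Jiang-Zou \cite{JZ} for threefolds. The optimal order of $\delta$ in relative dimension one was obtained by B.~Chen \cite{Ch1}, following Han-Jiang-Luo \cite{HJL}. We are not aware of earlier bounds of the optimal order in higher dimensions.

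We prove that the toric exponents are the correct ones in every dimension. For Fano varieties the result reads as follows (Corollary \ref{cor:Fano} and Theorem \ref{thm:birational}).

\begin{thm*}
For every $n$ there are constants $c,C>0$ with the following property. Let $0<\eps\leq1$ and let $X$ be a complex projective $\eps$-lc variety of dimension $n$ with $-K_X$ nef and big. Then:

a) $c\,\eps^{n}\leq(-K_X)^n\leq C\,\eps^{-(2^n-n-1)}$.

b) $|-mK_X|$ defines a birational map for every integer $m\geq C/\eps$.

c) $(X,tD)$ is klt for every effective $D\sim_\Q-K_X$ and every $0\leq t\leq c\,\eps^{2^n-1}$.
\end{thm*}

The relative statement, with $\delta=c\,\eps^{2^r}$, is Theorem \ref{thm:fibration}. Its exponent is optimal, and so are those in a) and b) for $n\geq2$. Assertion c) is a special case of Theorem \ref{thm:threshold} on pairs, where the exponent is again optimal. The constants $c$ and $C$ come from boundedness theorems and we do not compute them.

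We use Birkar's theorems only for singularities which do not depend on $\eps$. Following his strategy in \cite{Bi21,BiF}, we turn the divisor computing a threshold into an lc place of a bounded complement and then pass through a toroidal model to toric geometry. The use of Diophantine approximation in the toric problem goes back at least to Alexeev-Borisov \cite{AB14}. To keep track of $\eps$, we retain from the toroidal model only a system of rational functions of bounded degree in which the divisor is monomial. The characteristic polynomial of a pluricanonical form then gives a Lipschitz function on the space of monomial valuations, and Dirichlet's theorem yields the exponent $r+1$ for a Mori fiber space of relative dimension $r$. The powers of $2$ come from composing such fibrations.

Section 1 establishes the estimates for a single terminal Fano variety over a function field. Section 2 propagates them through towers of Mori fiber spaces. Section 3 treats volumes and anti-pluricanonical maps.

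\section{Monomial coordinates on Fano varieties over function fields}

\subsection{Forms and log discrepancies}

\begin{parn}\label{par:forms}
We work over $\mathbb{C}$, boundaries have rational coefficients, and $0<\eps\leq1$. The letters $c$ and $C$ denote positive constants which depend only on the dimension $n$ and may change from line to line. A quantity is \emph{bounded} if it is at most such a constant. We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over $X$. A pair $(X,B)$ with $B\geq0$ is $\eps$-lc if $a(E,X,B)\geq\eps$ for all $E$, exceptional or not. Rational connectedness of a variety refers to a resolution.

Let $L$ be a function field of dimension $n$. A \emph{divisor of} $L$ is a prime divisor on a normal model of $L$, identified with its valuation $\ord_E$. A \emph{form} is a nonzero rational $m$-canonical form $\omega$, for some $m\geq1$. We put
\[
A_\omega(E)=1+\tfrac1m\ord_E(\omega).
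\]
If $X$ is a normal model and $B=-\frac1m\dv(\omega)$, then $A_\omega(E)=a(E,X,B)$ whenever $E$ has a center on $X$. For $w=\kappa\ord_E$ with $\kappa>0$, we set $A_\omega(w)=\kappa A_\omega(E)$, and we extend $a(\cdot,X,B)$ in the same way. The restriction of $w$ to a subfield $L_0\supset\mathbb{C}$ is either trivial or divisorial. If $L/L_0$ is finite and $\omega$ comes from $L_0$, the Hurwitz formula says that $A_\omega(w)=A_\omega(w|_{L_0})$.
\end{parn}

\begin{parn}\label{par:setup}
In this section, $K\subset L$ is the function field of a smooth variety $V$, and $L=K(F)$ for a geometrically integral terminal Fano variety $F$ of dimension $r\geq1$ over $K$. We treat two cases together. In the \emph{absolute case}, $V$ is a point. In the \emph{local case}, $V$ carries a smooth prime divisor $D$, and may be replaced at any time by a neighborhood of the generic point of $D$.

We call a form $\omega$ \emph{admissible} if $A_\omega(E)\leq1$ for all prime divisors $E$ of $F$. It then determines an effective divisor on $F$ which is $\Q$-linearly equivalent to $-K_F$. We say that $\omega$ is \emph{lc}, resp.\ \emph{klt}, if $A_\omega(E)\geq0$, resp.\ $A_\omega(E)>0$, for all $E$ whose restriction to $K$ has a center on $V$.

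An algebraic closure of $K$ is abstractly isomorphic to $\mathbb{C}$. So by boundedness of terminal Fano varieties \cite[Theorem 1.1]{Bi21}, there is a bounded $\ell\geq1$ such that $H=-\ell K_F$ is very ample and $H^r$ is bounded. We say that $g\in L^*$ has \emph{degree at most} $b$ if it is a quotient of two sections of $bH$. By B\'ezout's theorem, if $g_1,\dots,g_r$ are algebraically independent over $K$ and have degrees at most $b_1,\dots,b_r$, then
\begin{equation}\label{eq:Bezout}
[L:K(g_1,\dots,g_r)]\leq b_1\cdots b_r\,H^r.
\end{equation}
\end{parn}

\begin{parn}\label{par:monomial}
Let $x=(x_1,\dots,x_r)$ be a transcendence basis of $L/K$. For $(q,p)\in\Q_{\geq0}\times\Q^r$, the monomial valuation $v_{q,p}$ of $K(x)$ is defined by
\[
v_{q,p}\Big(\sum\gamma_\alpha x^\alpha\Big)=\min_{\gamma_\alpha\neq0}\big(q\ord_D(\gamma_\alpha)+\langle p,\alpha\rangle\big).
\]
In the absolute case we only allow $q=0$. Let $\eta$ be a generator of $\omega_V(D)$, with $\eta=1$ in the absolute case, and put
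\[
\theta=\eta\wedge\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_r}{x_r}.
\]
On $V\times(\PP^1)^r$, the divisor $-\dv(\theta)$ is reduced with simple normal crossings, and its lc places are the nontrivial $v_{q,p}$, up to scaling. By \ref{par:forms}, $\theta$ is thus an lc form on $L$. Moreover, a divisorial valuation $w$ of $L$ centered over $V$ satisfies $A_\theta(w)=0$ if and only if it extends some $v_{q,p}$.
\end{parn}

\subsection{Coordinates of bounded degree at lc places}

We use the following case of Birkar's theorem on complements \cite[Theorems 1.7 and 1.8]{Bi19}. There is an integer $N=N(n)\geq2$ with this property: if $(Y,T)$ is an lc pair of dimension $n$ with $T$ reduced or zero, $Y$ is of Fano type over $V$, and $-(K_Y+T)$ is nef over $V$, then over a neighborhood of any given point of $V$ there is $\Delta\geq T$ such that $(Y,\Delta)$ is lc and $N(K_Y+\Delta)\sim0$. The next lemma is a standard consequence.

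\begin{lem}\label{lem:complement}
Let $\omega$ and $\omega_0$ be admissible forms, with $\omega$ lc and $\omega_0$ klt. Let $T$ be a divisor of $L$ with $A_\omega(T)=0$, which dominates $D$ in the local case. Then there is an admissible lc $N$-canonical form $\Omega$ with $A_\Omega(T)=0$.
\end{lem}

\begin{proof}
Take a smooth model $W$ of $L$, projective over $V$, on which $T$ is a divisor and whose generic fiber $W_K$ maps to $F$. Let $\Gamma$ and $\Gamma_0$ be the sub-boundaries on $W$ defined by $\omega$ and $\omega_0$. Let $\Sigma$ be the sum of the closures of the exceptional divisors of $W_K\to F$ other than $T$. We may assume that these divisors together have simple normal crossing support, and that their vertical components dominate $D$.

For small rational $s>0$, write $(1-s)\Gamma+s\Gamma_0=\Gamma^+-\Gamma^-$ as the difference of its positive and negative parts. The coefficients of $\Gamma^+$ are less than $1$, and $T$ is one of its components. Every component of $\Gamma$ with negative coefficient occurs in $\Gamma^-$. For small rational $s'>0$, the divisor $\Theta=\Gamma^++s'\Sigma$ is a klt boundary, and
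\[
K_W+\Theta\sim_\Q P:=\Gamma^-+s'\Sigma.
\]
By admissibility, the horizontal components of $P$ are exceptional over $F$. The divisor $\Theta$ is big over $V$, because its support on $W_K$ contains the preimage of an ample effective divisor of $F$.

By \cite{BCHM}, a $(K_W+\Theta)$-MMP over $V$ ends with a $\Q$-factorial model $Y$ on which $P_Y$ is semiample over $V$. Only components of $P$ are contracted, so $T$ and all prime divisors of $F$ appear on $Y$. Since $P|_{W_K}$ has Iitaka dimension $0$, the divisor $P_Y$ is vertical. In the local case, being nef over $V$, it is a multiple of the whole fiber over the generic point of $D$, and it does not contain $T$. So in both cases $P_Y=0$. Hence $K_Y+\Theta_Y\sim_\Q0$ and $Y$ is of Fano type over $V$. Furthermore $\Gamma_Y\geq T$, and $(Y,\Gamma_Y)$ is lc.

Now run an MMP over $V$ for $-(K_Y+T)\sim_\Q\Gamma_Y-T$. It does not contract $T$, and it ends with a model $Y'$, of Fano type over $V$, on which $-(K_{Y'}+T)$ is nef. The pair $(Y',T)$ is lc because $(Y',\Gamma_{Y'})$ is. Let $\Delta\geq T$ be an $N$-complement on $Y'$, and let $\Omega$ be an $N$-canonical form with divisor $-N\Delta$. It is lc and $A_\Omega(T)=0$. For every prime divisor $E$ of $Y$ we have
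\[
A_\Omega(E)\leq a(E,Y',T)\leq a(E,Y,T)\leq1,
\]
so $\Omega$ is admissible.
\end{proof}

\begin{prop}\label{prop:coordinates}
Under the hypotheses of Lemma \ref{lem:complement}, there is a transcendence basis $x_1,\dots,x_r$ of $L/K$, consisting of elements of bounded degree, such that $\ord_T$ extends a monomial valuation $v_{q,p}$.
\end{prop}

\begin{proof}
Let $\Omega$ be given by Lemma \ref{lem:complement}, and let $\Delta_F$ be the boundary it defines on $F$. Embed $F$ by $|H|$. Since $N\Delta_F$ is integral and linearly equivalent to $-NK_F$, both $F$ and $\Supp\Delta_F$ have bounded degree in a projective space of bounded dimension. So they define a $K$-point of a $\mathbb{C}$-scheme of finite type depending only on $n$. This scheme parametrizes geometrically integral subvarieties together with a reduced divisor.

We first prepare this parameter space. Let $S$ be an integral locally closed subscheme of it, with universal family $\mathcal{F}\to S$. Apply weak toroidalization \cite[Theorem 2.1]{AK00}, \cite[Theorem 1.1]{ADK13} to a projective closure of this family. After shrinking $S$, we get a log smooth morphism $(\mathcal{W},\mathcal{D})\to(\overline{S},\partial\overline{S})$ of smooth projective simple normal crossing pairs such that:
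\begin{itemize}
\item $S$ is open in $\overline{S}\setminus\partial\overline{S}$, and $\mathcal{W}$ has smooth geometrically integral fibers over $S$;
\item there is a fiberwise birational morphism $\mathcal{W}|_S\to\mathcal{F}$, and $\mathcal{D}$ contains the preimage of the universal divisor.
\end{itemize}
The sheaf of relative logarithmic differentials is locally free of rank $r$, and is generated by the $dx/x$ with $x$ locally invertible off $\mathcal{D}$. So $\mathcal{W}$ is covered by finitely many charts, on each of which its determinant is generated by some $dx_1/x_1\wedge\cdots\wedge dx_r/x_r$. Each of the finitely many functions $x_j$ involved is a quotient of two homogeneous polynomials on $\mathcal{F}$. We shrink $S$ so that the coefficients of these polynomials are regular and none of the polynomials vanishes identically on a fiber. By Noetherian induction, the parameter space is a finite union of such strata $S$. The degrees of all the $x_j$ are therefore bounded.

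Our $K$-point lies in one of the strata. After shrinking $V$, it extends to a morphism $V\to\overline{S}$ sending $V\setminus D$ into $S$, where $D=\emptyset$ in the absolute case. Let $(W,\Sigma)$ be the base change of $(\mathcal{W},\mathcal{D})$ to $(V,D)$ in the category of fine saturated log schemes. It is proper and log smooth over $(V,D)$, hence normal and toroidal, and logarithmic differentials commute with this base change \cite{Ka89,Ka94}. Thus $W$ is a model of $L$ and $\Sigma$ is the union of the preimages of $\mathcal{D}$ and $D$. On the preimage of each chart, the corresponding form $\theta$ of \ref{par:monomial} has divisor $-\Sigma$.

Choose a chart whose preimage $U\subset W$ meets the center of $T$, and write $\Omega=h\theta^N$. We claim that $h$ is regular on $U$. Along a component of $\Sigma$, we have $\ord(\Omega)\geq-N$ since $\Omega$ is lc. A horizontal prime divisor $E\not\subset\Sigma$ has a center on $F$ not contained in $\Supp\Delta_F$, so $A_\Omega(E)=a(E,F,0)\geq1$. Finally, after shrinking $V$, the form $\Omega$ has no vertical pole outside $\Sigma$. This proves the claim. Both terms on the right of
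\[
0=A_\Omega(T)=\tfrac1N\ord_T(h)+A_\theta(T)
\]
are therefore nonnegative. So $A_\theta(T)=0$, and we conclude by \ref{par:monomial}.
\end{proof}

\subsection{Approximation of monomial valuations}

\begin{parn}
Fix a transcendence basis $x$ of bounded degree. For an $m$-canonical form $\omega=g\theta^m$, put
\[
\lambda_\omega(q,p)=\min\big\{w(g)/m \;:\; w\text{ a valuation of $L$ extending }v_{q,p}\big\}.
\]
This function is positively homogeneous and vanishes at the origin. For $(q,p)\neq0$, we have $w(g)/m=A_\omega(w)$ by \ref{par:monomial}. Below, $\|\cdot\|$ is the sup norm.
\end{parn}

\begin{lem}\label{lem:Lipschitz}
There is a constant $C_1\geq1$, depending only on $n$, such that:

a) $|\lambda_\omega(q,p)-\lambda_\omega(q,p')|\leq C_1\|p-p'\|$ for every admissible form $\omega$.

b) If $(q,p)$ is a nonzero integral vector, every extension of $v_{q,p}$ to $L$ is of the form $\kappa\ord_E$ with $\kappa\geq1/C_1$.
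\end{lem}

\begin{proof}
Let $b$ bound the degrees of the $x_j$. The ramification indices of $L/K(x)$ are at most $b^rH^r$ by \eqref{eq:Bezout}, which gives b).

Let $\Theta\in|2rbH|$ be the sum of the divisors of the numerators and denominators of the $x_j$. On $F$ we have $\dv(\theta)\geq-\Theta$ and $\dv(\omega)\leq0$. Hence $\dv(g)\leq m\Theta$, and $g$ has degree at most $2rbm$. Let $Y^d+g_1Y^{d-1}+\cdots+g_d$ be the characteristic polynomial of $g$ over $K(x)$. Its Newton polygon gives
\begin{equation}\label{eq:Newton}
\lambda_\omega(q,p)=\min_{g_i\neq0}\frac{v_{q,p}(g_i)}{im}.
\end{equation}
Fix $j$, and view $L$ as the function field of a curve over $K_j=K(x_k:k\neq j)$, mapped to $\PP^1_{K_j}$ by $x_j$. The polar divisor of $g_i$ is at most the pushforward of the polar divisor of $g$. The latter has degree $[L:K_j(g)]\leq2rb^rH^rm$, or is zero if $g$ is algebraic over $K_j$. So each $g_i$ is a quotient of two polynomials of degree at most $Cm$ in each variable. It follows that $p\mapsto v_{q,p}(g_i)$ is $Cm$-Lipschitz, and a) follows from \eqref{eq:Newton}.
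\end{proof}

For two divisors $B_0$ and $B_1$, we write $B_t=(1-t)B_0+tB_1$.

\begin{prop}\label{prop:absolute}
Let $F$ be a complex terminal Fano variety of dimension $r\geq1$. Let $B_0$ and $B_1$ be effective divisors $\Q$-linearly equivalent to $-K_F$, with $(F,B_0)$ $\eps$-lc. Then $(F,B_t)$ is klt for $0\leq t\leq c\,\eps^r$.
\end{prop}

\begin{proof}
We may assume that $(F,B_t)$ is lc but not klt for some rational $t\leq1/2$, and we must bound $t$ from below. Let $\omega_0,\omega_1,\omega_t$ be forms defining $B_0,B_1,B_t$. Apply Proposition \ref{prop:coordinates} to an lc place of $\omega_t$. We obtain coordinates $x$ and a vector $u\in\Q^r$ with $\|u\|=1$ and $\lambda_{\omega_t}(0,u)\leq0$.

Put $Q=\lceil4C_1^2/\eps\rceil$. One coordinate of $u$ is $\pm1$. Dirichlet's theorem, applied to the others, gives an integer $1\leq k\leq Q^{r-1}$ and a nonzero $p\in\Z^r$ with $\|p-ku\|\leq1/Q$. By Lemma \ref{lem:Lipschitz}, some extension $w$ of $v_{0,p}$ satisfies $A_{\omega_t}(w)\leq C_1/Q$. The same lemma gives
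\[
A_{\omega_0}(w)\geq\eps/C_1,\qquad A_{\omega_1}(w)\geq\lambda_{\omega_1}(0,p)\geq-C_1\|p\|\geq-2C_1Q^{r-1}.
\]
Since $A_{\omega_t}=(1-t)A_{\omega_0}+tA_{\omega_1}$, we get
\[
\frac{\eps}{2C_1}-2C_1Q^{r-1}t\leq\frac{C_1}{Q}\leq\frac{\eps}{4C_1}.
\]
Hence $t\geq\eps/(8C_1^2Q^{r-1})\geq c\,\eps^r$.
\end{proof}

\begin{parn}\label{par:tau}
Let $f:X\to Z$ be a surjective morphism with connected fibers between normal projective varieties. Let $B\geq0$ be such that $K_X+B\sim_\Q f^*M$ for a $\Q$-Cartier divisor $M$, and assume that $(X,B)$ is klt over the generic point of $Z$. We call such data a \emph{log Calabi-Yau fibration}. For a prime divisor $D$ over $Z$, put
\[
\tau_{X,B}(D)=\inf\big\{a(w,X,B) \;:\; w\text{ divisorial},\ w|_{\mathbb{C}(Z)}=\ord_D\big\}.
\]
This is the lc threshold, possibly negative, of the pullback of $D$ over the generic point of $D$. It is rational and is attained on a log resolution. The coefficient of $D$ in the discriminant b-divisor of the fibration is $1-\tau_{X,B}(D)$. So the base, with its discriminant and moduli parts, is generalized $\delta$-lc exactly when $\tau_{X,B}\geq\delta$.
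\end{parn}

\begin{prop}\label{prop:local}
Let $f:(X,B)\to Z$ be a log Calabi-Yau fibration with $(X,B)$ $\eps$-lc, whose general fiber is a terminal Fano variety of dimension $r\geq1$. Then $\tau_{X,B}(D)\geq c\,\eps^{r+1}$ for every prime divisor $D$ over $Z$.
\end{prop}

\begin{proof}
Let $F$ be the generic fiber of $f$, and let $V$ be a small smooth neighborhood of the generic point of $D$ on a model of $Z$. There is an admissible form $\omega_B$ with $A_{\omega_B}=a(\cdot,X,B)$ on all divisors centered over $V$. Let $T$ compute $\tau=\tau_{X,B}(D)$. Adding to the boundary $\tau$ times, resp.\ $\tau-1$ times, the pullback of $D$, we get admissible forms which are lc, resp.\ klt, after shrinking $V$. The divisor $T$ is an lc place of the first one. So Proposition \ref{prop:coordinates} provides coordinates $x$ and a vector $u\in\Q^r$ with $\lambda_{\omega_B}(1,u)\leq\tau$.

Put $Q=\lceil2C_1^2/\eps\rceil$. Dirichlet's theorem gives an integer $1\leq q\leq Q^r$ and $p\in\Z^r$ with $\|p-qu\|\leq1/Q$. By Lemma \ref{lem:Lipschitz},
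\[
\frac{\eps}{C_1}\leq\lambda_{\omega_B}(q,p)\leq q\tau+\frac{C_1}{Q}\leq q\tau+\frac{\eps}{2C_1}.
\]
Hence $\tau\geq\eps/(2C_1Q^r)\geq c\,\eps^{r+1}$.
\end{proof}

\section{Towers of Mori fiber spaces}

\subsection{Singularities of the base of a fibration}

\begin{parn}\label{par:MMP}
Let $(X,B)\to Z$ be a log Calabi-Yau fibration with $(X,B)$ klt and with rationally connected general fibers of positive dimension. The base $Z$ may be a point. By \cite{BCHM}, we can take a small $\Q$-factorialization of $X$, then a $\Q$-factorial terminalization of that klt variety, and then run a $K$-MMP over $Z$. The outcome is a Mori fiber space $X'\to Z'$ over $Z$ whose general fiber is a terminal Fano variety.

Let $B'\geq0$ be any divisor on $X$ with $K_X+B'\sim_\Q0$ over $Z$. Its crepant transform on $X'$ is again effective. Indeed, the terminalization only extracts divisors of log discrepancy at most $1$, and the MMP extracts none. So in what follows we may replace $X$ by $X'$, for all such $B'$ at once.
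\end{parn}

\begin{thm}\label{thm:fibration}
Let $f:(X,B)\to Z$ be a log Calabi-Yau fibration with $(X,B)$ $\eps$-lc of dimension $n$. Assume that the general fiber of $f$ is rationally connected of dimension $r$. Then
\[
\tau_{X,B}(D)\geq c\,\eps^{2^r}
\]
for every prime divisor $D$ over $Z$. In particular, the fibers of $f$ over codimension one points of $Z$ have multiplicities at most $C\eps^{-2^r}$.
\end{thm}

\begin{proof}
We use induction on $r$, the case $r=0$ being clear. By \ref{par:MMP}, we may assume that $f$ factors through a Mori fiber space $X\to Z'$ with terminal general fiber of dimension $r'\geq1$. By Proposition \ref{prop:local} and Lemma \ref{lem:adjunction} below, there is a $c\,\eps^{r'+1}$-lc pair $(Z',\Delta)$ which is log Calabi-Yau over $Z$. The same lemma shows that $\tau_{X,B}(D)\geq\tau_{Z',\Delta}(D)$ for every $D$ over $Z$. The general fiber of $Z'\to Z$ is rationally connected of dimension $r-r'$. So the induction hypothesis gives
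\[
\tau_{X,B}(D)\geq c\,\eps^{(r'+1)2^{r-r'}}\geq c\,\eps^{2^r},
\]
because $r'+1\leq2^{r'}$. Finally, a component of multiplicity $e$ over the generic point of a prime divisor $D\subset Z$ forces $\tau_{X,B}(D)\leq1/e$.
\end{proof}

The lemma just invoked is a form of Ambro's canonical bundle formula, and its proof is that of \cite[Theorem 4.1]{Am05}.

\begin{lem}\label{lem:adjunction}
Let $f:(X,B)\to Z$ be a log Calabi-Yau fibration, with $K_X+B\sim_\Q f^*M$. There is a divisor $\Delta\geq0$ with $K_Z+\Delta\sim_\Q M$ such that
\[
a(w|_{\mathbb{C}(Z)},Z,\Delta)\leq a(w,X,B)
\]
for every divisorial valuation $w$ which is nontrivial on $\mathbb{C}(Z)$. If $\tau_{X,B}\geq\delta$ for some $0<\delta\leq1$, then $(Z,\Delta)$ can be chosen $\delta/2$-lc.
\end{lem}

\begin{proof}
For a birational model $Z'\to Z$, let $B_{Z'}=\sum(1-\tau_{X,B}(D))D$, and define $M_{Z'}$ by requiring $K_{Z'}+B_{Z'}+M_{Z'}$ to be the pullback of $M$. The divisor $B$ is effective and $(X,B)$ is klt over the generic point of $Z$. So \cite[Theorem 0.2]{Am04} and \cite[Theorem 3.3]{Am05} show that on a sufficiently high smooth model $Z'$:
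\begin{itemize}
\item $a(D,Z',B_{Z'})=\tau_{X,B}(D)$ for all $D$ over $Z'$;
\item $M_{Z'}$ is $\Q$-linearly equivalent to the pullback of a nef and big divisor under a contraction of $Z'$.
\end{itemize}
By Kodaira's lemma, there is $G\geq0$ such that $M_{Z'}-G/j$ is semiample for all $j\geq1$. We may assume that $\Supp B_{Z'}\cup\Supp G$ has simple normal crossings. Let $A_j\sim_\Q M_{Z'}-G/j$ be a general effective divisor with coefficients at most $1/2$, and let $\Delta$ be the pushforward of $\Delta'=B_{Z'}+G/j+A_j$.

Then $(Z',\Delta')$ is crepant to $(Z,\Delta)$, and $\Delta'\geq B_{Z'}$ gives the inequality. Since $B\geq0$, we have $\tau_{X,B}(D)\leq1$ for prime divisors $D\subset Z$, so $\Delta\geq0$. If $\tau_{X,B}\geq\delta$ and $j$ is large, the coefficients of $\Delta'$ are at most $1-\delta/2$, which proves the last assertion.
\end{proof}

\subsection{Thresholds of anticanonical divisors}

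\begin{thm}\label{thm:threshold}
Let $X$ be a rationally connected normal projective variety of dimension $n\geq1$. Let $B_0$ and $B_1$ be effective divisors with $K_X+B_i\sim_\Q0$, and assume that $(X,B_0)$ is $\eps$-lc. Then $(X,(1-t)B_0+tB_1)$ is klt for $0\leq t\leq c\,\eps^{2^n-1}$.
\end{thm}

\begin{proof}
We use induction on $n$. By \ref{par:MMP}, we may assume that there is a Mori fiber space $X\to Z$ with terminal general fiber of dimension $r\geq1$. Put $k=n-r$. Proposition \ref{prop:absolute}, applied to a general fiber, gives a rational number $t_1$ with $c\,\eps^r\leq t_1\leq1$ such that $(X,B_{t_1})$ is klt over the generic point of $Z$. If $k=0$ we are done.

Otherwise, apply Lemma \ref{lem:adjunction} to $B_0$ and to $B_{t_1}$. We get effective divisors $\Delta_0$ and $\Delta_1$ on $Z$ with $K_Z+\Delta_i\sim_\Q0$. By Proposition \ref{prop:local}, we can take $(Z,\Delta_0)$ to be $c\,\eps^{r+1}$-lc. By induction, $(Z,\Delta_s)$ is klt for some $s$ with $c\,\eps^{(r+1)(2^k-1)}\leq s\leq1$.

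Consider $B_{st_1}=(1-s)B_0+sB_{t_1}$. Divisorial valuations which are trivial on $\mathbb{C}(Z)$ have positive log discrepancy for it. For any other divisorial valuation $w$,
\[
a(w,X,B_{st_1})\geq a(w|_{\mathbb{C}(Z)},Z,\Delta_s)>0.
\]
So $(X,B_t)$ is klt for all $0\leq t\leq st_1$. It remains to note that
\[
r+(r+1)(2^k-1)=(r+1)2^k-1\leq2^n-1.\qedhere
\]
\end{proof}

The next two examples are essentially those of Ambro \cite{Am16} and B.~Chen \cite{Ch2}. We include the verifications.

\begin{example}\label{ex:simplex}
Let $\eps=1/q$ for an integer $q\geq2$. Put $u_1=q$ and $u_{i+1}=u_i(u_i+1)$, so that $u_{n+1}\geq q^{2^n}$ and $\sum_{i\leq n}1/(u_i+1)=1/q-1/u_{n+1}$. On $\mathbb{R}^n$, let
\[
l(y)=\frac{u_{n+1}}{q}\sum_{i=1}^n\frac{y_i}{u_i+1},\qquad\varphi(y)=\max\{-y_1/q,\dots,-y_n/q,\,l(y)\}.
\]
With $\mathbf{1}=(1,\dots,1)$, the simplex $P=\{\varphi\leq1\}$ has the integral vertices $-q\mathbf{1}$ and $(u_i+1)e_i-q\mathbf{1}$. So $\varphi$ is the log discrepancy function of a toric log Fano pair $(X,B)$ of Picard rank one. A nonzero $y\in\Z^n$ either has a negative coordinate or satisfies $l(y)\geq1$. Hence $(X,B)$ is $\eps$-lc.

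The linear form $l$ defines an effective invariant divisor $D\sim_\Q-(K_X+B)$ whose order along $y$ is $\varphi(y)-l(y)$. At $y=-q\mathbf{1}$ this order is $u_{n+1}/q$. So $(X,B+tD)$ is not klt for $t=q/u_{n+1}\leq\eps^{2^n-1}$. Taking $B_1=B+D$, and for $B_0$ the sum of $B$ and a general effective divisor $\Q$-linearly equivalent to $-(K_X+B)$, we see that the exponent in Theorem \ref{thm:threshold} is optimal.

The barycentric coordinates of the origin in $P$ are $\beta_0=q/u_{n+1}$ and $\beta_i=q/(u_i+1)$. Since $n!\vol(P)=\prod(u_i+1)$, the formula for the volume of the polar simplex gives
\[
(-K_X)^n\geq(-K_X-B)^n=\frac{1}{n!\vol(P)\,\beta_0\cdots\beta_n}=\frac{u_{n+1}}{q^{n+1}}\geq\eps^{-(2^n-n-1)}.
\]
\end{example}

\begin{example}
Keep this notation with $n$ replaced by $r$, and put $e=u_{r+1}-1$. Joining the cones over the facets of $P\times\{0\}$ to the primitive vectors $(-q\mathbf{1},e)$ and $(0,-1)$ of $\Z^r\times\Z$, we obtain a toric fibration $X\to\PP^1$ of relative dimension $r$. One of its fibers has multiplicity $e\geq\eps^{-2^r}-1$. Give $X$ the boundary $B$ with log discrepancy function
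\[
\psi(y,h)=\varphi\Big(y+\frac{hq}{e}\mathbf{1}\Big)+\frac he\quad(h\geq0),\qquad\psi(y,h)=\varphi(y)-h\quad(h\leq0).
\]
Let $(y,h)$ be integral with $h>0$. If some $y_i$ is negative, then $\psi(y,h)\geq1/q$. Otherwise $\psi(y,h)\geq hu_{r+1}/(eq)\geq1/q$. So $(X,B)$ is $\eps$-lc, and $-(K_X+B)$ is ample over $\PP^1$. Adding a general relatively ample divisor to $B$ produces an $\eps$-lc log Calabi-Yau fibration. The exponent in Theorem \ref{thm:fibration} is therefore optimal.
\end{example}

\section{Anticanonical volumes and anti-pluricanonical maps}

\subsection{The upper bound}

Multiplicities at a general point do not detect the correct exponent, because the successive bases of a tower contribute at different scales. We use weighted multiplicities adapted to the tower instead.

\begin{thm}\label{thm:volume}
Let $(X,B)$ be a rationally connected projective $\eps$-lc pair of dimension $n$ with $K_X+B\sim_\Q0$. At a general point of $X$ there are local coordinates and positive rational weights $w_1,\dots,w_n$, with
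\[
w_1\cdots w_n\geq c\,\eps^{2^n-n-1},
\]
whose monomial valuation $v$ satisfies $v(D)\leq1$ for every effective $D\sim_\Q-K_X$. Consequently
\[
\vol(-K_X)\leq C\,\eps^{-(2^n-n-1)}.
\]
\end{thm}

\begin{proof}
The first assertion implies that $H^0(X,-mK_X)$ injects into the space spanned by the monomials of weight at most $m$. That space has dimension $m^n/(n!\,w_1\cdots w_n)+o(m^n)$, so the second assertion follows.

We prove the first by induction on $n$, the case $n=0$ being empty. By \ref{par:MMP}, we may assume that there is a Mori fiber space $f:X\to Z$ with terminal general fiber of dimension $r\geq1$. Put $k=n-r$. By Proposition \ref{prop:local} and Lemma \ref{lem:adjunction}, $Z$ carries a $c\,\eps^{r+1}$-lc log Calabi-Yau boundary. So at a general point $z\in Z$ there are coordinates $z_1,\dots,z_k$ and weights $w'_1,\dots,w'_k$, with
\[
w'_1\cdots w'_k\geq c\,\eps^{(r+1)(2^k-k-1)},
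\]
whose monomial valuation $v'$ is at most $1$ on all effective divisors $\Q$-linearly equivalent to $-K_Z$. We may assume that $f$ is flat over $z$ and that $F=f^{-1}(z)$ is a terminal Fano variety. Let $\tilde v$ be the monomial valuation along $F$ with the same coordinates and weights. It restricts to $v'$, and it is trivial if $k=0$. Fix a rational $t$ with $c\,\eps^r\leq t\leq1$ to which Proposition \ref{prop:absolute} applies.

Let $D\sim_\Q-K_X$ be effective. We claim that
\begin{equation}\label{eq:vertical}
t\,\tilde v(D)\leq1.
\end{equation}
We may assume $k>0$. The pair $(X,(1-t)B+tD)$ is klt over the generic point of $Z$. Lemma \ref{lem:adjunction} gives an effective $\Delta\sim_\Q-K_Z$ with
\[
\sum w'_i-v'(\Delta)=a(v',Z,\Delta)\leq a(\tilde v,X,(1-t)B+tD)\leq\sum w'_i-t\,\tilde v(D).
\]
Since $v'(\Delta)\leq1$, this proves \eqref{eq:vertical}.

Take a smooth point $x\in F$ and complete the $z_i$ to local coordinates $y_1,\dots,y_r,z_1,\dots,z_k$ at $x$. Let $v$ give weight $1$ to each $y_j$ and weight $tw'_i$ to $z_i$. Write $D=\frac1m\dv(\sigma)$, where $mK_X$ is Cartier and $\sigma\in H^0(X,-mK_X)$. By flatness, the graded algebra of the filtration of $\mathcal{O}_X$ defined by $\tilde v$ is $\mathcal{O}_F[z_1,\dots,z_k]$. So the initial form of $\sigma$ is a nonzero sum $\sum\sigma_\beta z^\beta$, with $\sigma_\beta\in H^0(F,-mK_F)$ and $\langle w',\beta\rangle=\tilde v(\sigma)$. With $H$ as in \ref{par:setup}, a nonzero $\sigma_\beta$ vanishes at $x$ to order at most $(-mK_F)\cdot H^{r-1}\leq Cm$. The Taylor expansion of $\sigma$ at $x$ therefore contains a monomial $y^\alpha z^\beta$ with $|\alpha|\leq Cm$ and $\langle w',\beta\rangle=\tilde v(\sigma)$. By \eqref{eq:vertical},
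\[
v(D)\leq C+t\,\tilde v(D)\leq C+1.
\]
Divide all weights by $C+1$. Their product is then at least $c\,t^kw'_1\cdots w'_k$, and
\[
rk+(r+1)(2^k-k-1)=(r+1)2^k-n-1\leq2^n-n-1.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:Fano}
Let $X$ be a projective $\eps$-lc variety of dimension $n$ with $-K_X$ nef and big. Then $(-K_X)^n\leq C\eps^{-(2^n-n-1)}$. Furthermore, $(X,tD)$ is klt for every effective $D\sim_\Q-K_X$ and every $0\leq t\leq c\,\eps^{2^n-1}$.
\end{cor}

\begin{proof}
The variety $X$ is rationally connected by \cite{Zh06}, and $-K_X$ is semiample by the base point free theorem. For $m\geq2$ sufficiently divisible, let $mB$ be a general member of $|-mK_X|$. Then $(X,B)$ is $\eps/2$-lc, and we apply Theorems \ref{thm:volume} and \ref{thm:threshold}.
\end{proof}

Example \ref{ex:simplex} shows that the exponent of this volume bound is optimal.

\subsection{Effective birationality and the lower bound}

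Here we use Birkar's theorem on polarized varieties \cite[Theorem 1.1]{Bi23}, in the following form. Given $n$ and $\eps_0>0$, there is an integer $m_0$ with this property. Let $Y$ be a projective $\eps_0$-lc variety of dimension $n$, and let $M$ be a nef and big $\Q$-divisor with $M-K_Y$ pseudo-effective. Suppose that $M$ is the sum of an integral pseudo-effective divisor and an effective divisor whose nonzero coefficients are at least $1$. Then $|\lfloor jM\rfloor|$ defines a birational map for every integer $j\geq m_0$. We apply this with an $\eps_0$ depending only on $n$.

\begin{thm}\label{thm:birational}
Let $X$ be a projective $\eps$-lc variety of dimension $n$ with $-K_X$ nef and big. Then $|-mK_X|$ defines a birational map for every integer $m\geq C/\eps$, and $(-K_X)^n\geq c\,\eps^n$.
\end{thm}

\begin{proof}
Let $\Delta$ be an $N$-complement of $X$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $\pi:Y\to X$ extracting exactly the finitely many divisors $E$ with $a(E,X,0)<1/N$. Let $G$ be their sum. The divisor $\pi^*K_X-K_Y$ is effective, so $Y$ is $1/N$-lc.

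For a component $E$ of $G$, the number $a(E,X,\Delta)$ is a nonnegative multiple of $1/N$ smaller than $1/N$, hence zero. So the coefficient of $E$ in $\pi^*\Delta$ is $a(E,X,0)\geq\eps$. With $k=\lceil1/\eps\rceil$, we get $G\leq k\pi^*\Delta$. Put
\[
M=\pi^*(-K_X+2kN\Delta).
\]
This divisor is nef and big, $M-K_Y$ is big, and the fractional part $\{M\}$ is supported on $G$. Write
\[
M=(\lfloor M\rfloor-G)+(\{M\}+G).
\]
The first term is integral, and it is pseudo-effective since $\lfloor M\rfloor-G\geq M-2G\geq-\pi^*K_X$. The nonzero coefficients of the second term are at least $1$. Birkar's theorem with $\eps_0=1/N$ shows that $|-j(2kN+1)K_X|$ is birational for all $j\geq m_0$.

Let $m\geq(m_0+N)(2kN+1)$, and choose $j\equiv m\pmod N$ with $m_0\leq j<m_0+N$. Then $m-j(2kN+1)$ is a nonnegative multiple of $N$. Since $|-NK_X|\neq\emptyset$, the system $|-mK_X|$ is birational. In particular $m^n(-K_X)^n\geq1$, which gives the lower bound for the volume.
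\end{proof}

\begin{example}
Let $n,k\geq2$ and $d=k^n-1$. Let $X$ be the quotient of $(\PP^1)^n$ by $\mu_d$ acting with weights $1,k,\dots,k^{n-1}$. The weights are prime to $d$, so the action is free in codimension one and $(-K_X)^n=2^nn!/d$. The log discrepancy function of $X$ is the $\ell^1$-norm on the lattice $\Z^n+\Z\cdot\frac1d(1,k,\dots,k^{n-1})$.

Modulo $\Z^n$, multiplication by $k$ permutes the coordinates of a lattice vector cyclically. If all coordinates were at distance less than $1/(2k)$ from $\Z$, multiplication by $k$ would multiply the largest of these distances by $k$, so the vector would be integral. Hence $X$ is $\eps$-lc for $\eps=1/(2k)$, while $(-K_X)^n\leq C\eps^n$. It follows that $|-mK_X|$ is not birational for $m<c/\eps$. Both exponents in Theorem \ref{thm:birational} are thus optimal.
\end{example}

\end{document}
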